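# Minimum k-Cut in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized (1+ε)-approximation for weighted Minimum k-Cut that runs in time (2/ε)^{O(k)} n^{O(1)}. This improves the (k/ε)^{O(k)} n^{O(1)} scheme of Lokshtanov, Saurabh and Surianarayanan. For unweighted multigraphs with optimum s, we find an optimal k-cut in randomized time (2+s/k)^{O(k)} n^{O(1)} and in deterministic time 2^{O(s)} n^{O(1)}. The last bound settles an open problem posed by the same authors.

## 1. Introduction

In Minimum k-Cut we are given a multigraph G = (V,E) with nonnegative rational edge weights w and an integer 2 ≤ k ≤ n = |V|. We must partition V into k nonempty parts so as to minimize the weight of the edges between parts. Let OPT be this minimum. For unit weights we also call it s. The notation O\* hides a polynomial in the input length whose degree is an absolute constant.

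### Previous results

*Approximation.* Saran and Vazirani [SV] gave a polynomial-time 2-approximation. No smaller constant is achievable in polynomial time under the Small Set Expansion Hypothesis [Man1], and the exact problem is W[1]-hard in k [DEF+].

Gupta, Lee and Li obtained ratio 1.9997 in time O\*(2^{O(k⁶)}) and then 1.81 in time O\*(2^{O(k²)}) [GLL1, GLL2]. Kawarabayashi and Lin [KL] obtained 5/3+ε in time O\*(2^{O(k² log k)}). Lokshtanov, Saurabh and Surianarayanan [LSS] obtained 1+ε in time O\*((k/ε)^{O(k)}). In 2026, Li and Vaughn [LV] made the dependence on the graph size near-linear for unweighted multigraphs, but the factor (k/ε)^{O(k)} remained.

Time O\*((1/ε)^{O(k)}) was known for the related Minimum k-Vertex Cover problem [Man2]. For k-Cut, to my knowledge, no constant ratio below 2 was known in time O\*(2^{O(k)}).

*Exact algorithms parameterized by s.* The problem is fixed-parameter tractable in s [KT]. The dependence was improved to s^{O(s²)} [CCH+], then s^{O(s)} [CKL+], then s^{O(k)} [LSS]. Li and Vaughn [LV] give time O(|E|) + k^{O(k)} s^{6k−6} n (log n)^{O(k)}. None of these bounds beats 2^{O(s log s)} when k = Θ(s).

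In [LSS, Section 7], the existence of an O\*(2^{O(s)}) algorithm is posed as "an intriguing open problem". Such running times were recently achieved for the two-part problem Minimum Bisection [AKW, Kum].

### New results

**Theorem 1.**

(a) For 0 < ε ≤ 1, a (1+ε)-approximate k-cut of a weighted graph can be found with probability at least 1/2 in time O\*((2/ε)^{O(k)}).

(b) A minimum k-cut of an unweighted multigraph can be found with probability at least 1/2 in time O\*((2+s/k)^{O(k)}).

(c) A minimum k-cut of an unweighted multigraph can be found deterministically in time O\*(2^{O(s)}).

Part (a) does not conflict with the conditional optimality statement in [LSS]. That statement takes ε inverse-polynomial in n, where the two bounds agree.

Parts (a) and (b) follow from one trade-off.

**Theorem 2.** Given G, w, k and a rational δ > 0, a randomized algorithm running in time O\*((2 + OPT/(kδ))^{O(k)}) finds, with probability at least 1/2, a k-cut of weight at most OPT + 48kδ. If every edge has weight at least δ, the term 48kδ can be omitted.

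### Method

Our algorithm is in the spirit of the *sampling with a black box* idea of Esmer and Kulik [EK]: draw a cheap random sample, finish with an exponential-time black box, and repeat. Their analysis has two key features. Imperfections of the sample are charged to the approximation ratio. The success event is exponentially unlikely, and its probability is balanced against the cost of the black box. Their theorems concern vertex deletion, but both features have analogues here.

Our sample is an auxiliary graph called a *guide*. The guide should record how the optimal parts are connected, and the connections it misses are charged to the error. The black box takes time exponential in the number of guide edges that cross the optimum. A sample dense enough to be typically useful has about k/ε such edges. We thin it, and aim for the rare event that O(k) needed edges survive and no other crossing edge does. This event has probability (ε/2)^{O(k)}.

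The black box is new and occupies Sections 4–7. Like [LSS], it is based on an unbreakable decomposition.

## 2. Preliminaries and the black box

Loops are ignored, and parallel edges are kept under contraction. For a partition P, let |P| be its number of parts and w(P) the weight of its crossing edges. Let P[Z] be the partition that P induces on a set Z. Merging parts never increases the weight, so it suffices to find partitions with *at least* k parts.

For an unweighted multigraph F, let d_F(X) be the number of edges leaving X. For a function μ on vertices, μ(X) is its sum over X. Brackets around a condition denote its 0/1 indicator.

We use the following published results.

* **F1** [SV]. A k-cut of weight at most 2·OPT can be computed in deterministic polynomial time.
* **F2** [Tho; see also CQX]. For a connected weighted graph, one can compute in deterministic polynomial time a list of spanning trees, one of which has at most 2k−2 edges crossing some minimum k-cut.
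* **F3** (important cuts [Mar, CLL]; see [CFK+, Section 8.2]). Given a multigraph F, vertices v ≠ r and an integer ℓ, one can list in time O\*(4^ℓ) at most 4^ℓ sets X with r ∉ X and d_F(X) ≤ ℓ. Every connected set U with v ∈ U, r ∉ U and d_F(U) ≤ ℓ is contained in a listed set.
* **F4** [NSS]. One can construct in time 2^{O(t)} n^{O(1)} a family of maps from an n-element set to {1,…,t} such that, on every subset of size at most t, some map is injective.
* **F5** (st-numbering [LEC]). A connected multigraph with no cut vertex has a vertex ordering in which every nonempty prefix and suffix is connected.

### Guides

Let V = {1,…,n}. The *line* L is the path with edges {v,v+1}. It need not be a subgraph of G. We will often use the following observation:

> A set left by at most ℓ line edges, where ℓ ≥ 1, is a union of at most ℓ intervals.

A *guide* is an unweighted multigraph H on V that contains L. For a partition P of V we use these terms.

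* A *breakpoint* is a line edge crossing P, and b(P) is the number of breakpoints.
* h(P) is the number of edges of H crossing P. Thus b(P) ≤ h(P).
* P is *H-connected* if every part induces a connected subgraph of H.
* The *excess* of P is

  ex_H(P) = Σ_{C∈P} w({uv ∈ E : u and v lie in different components of H−C}).

Adding edges to H cannot increase the excess. If H contains all edges of G, the excess is zero.

**Theorem 3 (black box).** Suppose we are given G, w, k, a guide H, an integer t ≥ 1 and rationals β ≥ tδ > 0, where every edge weight is at most β. Put R = β/(tδ). There is a deterministic algorithm that runs in time O\*((2R)^{O(t)}) and returns either nothing or a partition with at least k parts.

If P is H-connected with |P| ≥ k, h(P) ≤ t and w(P) ≤ β, then the algorithm returns a partition of weight at most

w(P) + ex_H(P) + 4δ·b(P).

If every edge weight is at least δ, the last term can be omitted.

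## 3. Sampling a guide

In this section we derive Theorems 1 and 2 from Theorem 3. A *δ-sample* of a weighted edge set contains each edge e independently with probability min(1, w(e)/δ). The next lemma is a weighted form of the sampling lemma of Karger, Klein and Tarjan [KKT].

**Lemma 4.** Let F be a graph with q components, and let E₀ be a weighted edge set on the same vertices. Add a δ-sample of E₀ to F. The expected weight of the edges of E₀ joining different components of the result is at most (q−1)δ.

*Proof.* Reveal the sample one edge at a time. Call e *open* if, at its turn, its ends lie in different components of the current graph. At most q−1 open edges are added, and whether e is open is independent of its own coin. Hence

Σ_{e: w(e)<δ} Pr[e is open]·w(e)/δ ≤ q−1.

An edge joining different final components was open and was not added. In particular, its weight is less than δ. ∎

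### Proof of Theorem 2

**Preprocessing.** Delete edges of weight zero. If there are at least k components, we are done. If there are c < k components, identify one vertex from each and replace k by k−c+1. Deleting any edge set increases the number of components by the same amount before and after this identification. The instance is therefore equivalent, and the claimed bounds do not increase. So assume G is connected.

By F1, compute s₀ with OPT ≤ s₀ ≤ 2·OPT. Contract all edges heavier than s₀, which does not change OPT.

Try every tree from F2, and number the vertices in its depth-first preorder. An Euler tour uses each tree edge twice. So for one of the trees, some optimal partition P\* has at most 4k−4 breakpoints. We analyze this choice. Set

N = 4k, t = 2N, β = s₀ + 4Nδ, R = β/(tδ) = 2 + s₀/(8kδ).

**One trial.**

1. Draw independent δ-samples E₁ and E₂ of E.
2. Keep each edge of the disjoint union E₁ ⊎ E₂ independently with probability 1/R.
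3. Let H consist of L and the kept edges, and run the black box.

**Analysis of step 1.** Consider the graph formed by the edges of L and E₁ that do not cross P\*, and let P be its partition into components. Then P refines P\* and has the same breakpoints. The line without these breakpoints has at most N components. Lemma 4, applied to the edges of G that do not cross P\*, gives

𝔼[w(P) − OPT] ≤ Nδ. (1)

Choose a set F₁ ⊆ E₁ of at most N edges, none crossing P, such that P is (L+F₁)-connected.

For a guide J, define

κ(J) = Σ_{C∈P} (number of components of J−C, minus 1).

In κ(L), the term for C is at most the number of maximal intervals of C. Hence κ(L+F₁) ≤ κ(L) ≤ N. Condition on E₁, and apply Lemma 4 to (L+F₁)−C and the edges of G−C, for each part C. Summing gives

𝔼[ex_{L+F₁+E₂}(P)] ≤ Nδ. (2)

Starting from L+F₁, repeatedly add an edge of E₂ that decreases κ, until there is none. This adds a set F₂ of at most N edges. For every part C, the graphs (L+F₁+F₂)−C and (L+F₁+E₂)−C have the same components. The two guides therefore have the same excess.

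Let Λ be the number of edges of E₁ ⊎ E₂ that cross P. An edge of E₁ that crosses P also crosses P\*, and E₂ is independent of P. Thus

𝔼[Λ] ≤ OPT/δ + (OPT + Nδ)/δ ≤ 2Rt. (3)

Apply Markov's inequality to (1), (2) and (3). With probability at least 1/4, all of the following hold:

w(P) ≤ OPT + 4Nδ ≤ β, ex_{L+F₁+F₂}(P) ≤ 4Nδ, Λ ≤ 8Rt.

**Analysis of step 2.** Fix such an outcome. Consider the event that all of F₁ ∪ F₂ is kept and every other sampled edge crossing P is dropped. Since R ≥ 2, its probability is at least

R^{−t}(1−1/R)^{8Rt} ≥ R^{−t}4^{−8t}.

On this event, P is H-connected, h(P) ≤ b(P) + |F₂| ≤ t, and ex_H(P) ≤ 4Nδ. Theorem 3 then returns a partition of weight at most OPT + 12Nδ = OPT + 48kδ.

If all weights are at least δ, then E₁ = E₂ = E. In that case w(P) = OPT and the excess is zero, so the returned partition is optimal.

**Repetition.** Run ⌈4R^t4^{8t}⌉ trials for each tree and keep the best partition. This succeeds with probability at least 1−1/e. The total time is O\*((2R)^{O(k)}), as required. ∎

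### Proof of Theorem 1

The case OPT = 0 is trivial. For (a), apply Theorem 2 with δ = εs₀/(96k). For (b), apply it with δ = 1.

For (c), preprocess as above, but do not sample. Run the black box with H = L+E, δ = 1 and t = β = s₀+4k, so that R = 1. The parts of P\* are connected in G: otherwise we could split a part for free and merge two adjacent parts. Also h(P\*) ≤ t and ex_H(P\*) = 0, so the result is optimal. Since G is connected, k ≤ s+1 and therefore t = O(s). ∎

## 4. Reducing the black box to rigid partitions

From now on, fix an input as in Theorem 3. Let H/P be the multigraph obtained from H by contracting every part of P.

Call P *rigid* if it is H-connected, has at least two parts, and H/P has no cut vertex. A *target* is a rigid partition P with h(P) ≤ t and w(P) ≤ β.

**Proposition 5.** In deterministic time O\*((2R)^{O(t)}) one can compute, for each j, either nothing or a partition Q_j with at least j parts. For every target P, the partition Q_{|P|} exists and has weight at most w(P) + 4δ·b(P). If all weights are at least δ, the last term can be omitted.

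We combine rigid partitions by color coding [AYZ], much as [Man2] combines connected pieces.

*Proof of Theorem 3 from Proposition 5.*

**Algorithm.** Try every coloring of the line edges given by F4. For each Γ ⊆ {1,…,t}, contract in both G and H the line edges whose colors lie outside Γ. The contracted line is again a path. Apply Proposition 5 and undo the contraction. This gives partitions Q(Γ,j) with at least j parts, all of whose breakpoints have colors in Γ.

By dynamic programming over subsets, in time O\*(3^t), choose pairwise disjoint sets Γ_a and integers j_a ≥ 2 that minimize Σ_a w(Q(Γ_a,j_a)) subject to Σ_a (j_a−1) ≥ k−1. Form the common refinement of the chosen partitions. Its weight is at most the sum of their weights. Return the best result over all colorings.

**The output has at least k parts.** Call v > 1 a *leader* of a partition if v is the least vertex of its part. A partition with j parts has j−1 leaders, and a leader remains a leader under refinement.

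If v is a leader, then {v−1,v} is a breakpoint. The chosen partitions have disjoint sets of breakpoints, and hence disjoint sets of leaders. Their common refinement therefore has at least k−1 leaders.

**The output is light.** Let P be as in Theorem 3, and take a coloring that is injective on its breakpoints. Consider the blocks of H/P, that is, its maximal connected subgraphs with no cut vertex. For a block B, let P_B be the partition of V into the components of H−E(B).

Each component of (H/P)−E(B) contains exactly one vertex of B. Thus P_B coarsens P, it is H-connected, and H/P_B is isomorphic to B. So P_B is a target.

The breakpoints of P_B are the line edges in B. Their color sets Γ_B are therefore pairwise disjoint, and P_B remains a target after the contraction for Γ_B. Moreover,

Σ_B (|P_B|−1) = |P|−1 and Σ_B b(P_B) = b(P).

Finally, consider an edge of G with ends in distinct parts A and A′. Suppose the path from A to A′ in the block–vertex incidence tree of H/P contains q blocks. The edge crosses P_B for exactly these q blocks. It contributes to the excess for exactly the q−1 parts in the interior of the path. Therefore

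Σ_B w(P_B) = w(P) + ex_H(P).

The choice (Γ_B, |P_B|) is available to the dynamic program, and Proposition 5 gives the claimed bound. ∎

It remains to prove Proposition 5.

## 5. Three enumeration lemmas

A *t-set* is a nonempty set U ⊆ V such that H[U] is connected and d_H(U) ≤ t. Lemmas 6 and 8 attach a sink to H and apply F3. This device is also used in [AKW].

**Lemma 6 (containers).** Given μ: V → ℚ≥0 and M > 0, one can list in time O\*(2^{O(t)}) sets X with d_H(X) ≤ 3t and μ(X) ≤ 6M. Every t-set U with μ(U) ≤ M is contained in a listed set.

*Proof.* Let ψ(v) = (t/M)·μ({1,…,v}), with ψ(0) = 0, and let m(v) = ⌊ψ(v)⌋ − ⌊ψ(v−1)⌋. Every interval I satisfies

|m(I) − (t/M)μ(I)| < 1.

Join each v to a new sink r by m(v) parallel edges. Multiplicities can be capped at 3t+1 without affecting cuts of size at most 3t. Apply F3 with ℓ = 3t, trying every source v.

A t-set U is a union of at most t intervals. If μ(U) ≤ M, then m(U) ≤ 2t. So at most 3t edges leave U in the new graph, and U lies in a listed set.

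Every listed X satisfies d_H(X) ≤ 3t and m(X) ≤ 3t. It is a union of at most 3t intervals, so (t/M)μ(X) ≤ 6t. ∎

**Lemma 7 (heavy subsets).** Given μ and M as above, one can list in time O\*(2^{O(t)}) a family of sets such that every t-set U with M/2 ≤ μ(U) ≤ M contains a listed set A with μ(A) ≥ μ(U)/2.

*Proof.* For each container X from Lemma 6, scan the line while summing μ over the vertices of X. Whenever the running sum reaches M/(4t), make the current vertex a singleton interval and reset the sum. This happens at most 24t times.

The singletons and the gaps between them split V into at most 48t+1 intervals. Every non-singleton interval I has μ(I∩X) < M/(4t). List all unions of these intervals.

Suppose U ⊆ X, and let A be the union of the intervals contained in U. An interval that meets U without being contained in it contains a line edge leaving U. There are at most t such intervals, and none is a singleton. Hence μ(U∖A) ≤ M/4 ≤ μ(U)/2. ∎

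**Lemma 8 (induced partitions).** Given Z ⊆ V, one can list in time O\*(2^{O(|Z|+t)}) partitions of Z that include P[Z] for every H-connected P with h(P) ≤ t.

*Proof.* Join each vertex of Z to a new sink by one edge. We guess the classes of P[Z] one at a time.

Let v be the least unassigned vertex of Z, and let C be its part in P. Guess ℓ = d_H(C) + |C∩Z|. By F3, C lies in one of at most 4^ℓ sets X. Each of them has |X∩Z| ≤ ℓ, because of the sink edges. So there are at most 8^ℓ choices for C∩Z.

The successive values of ℓ are positive and sum to at most |Z|+2t. There are at most 2^{|Z|+2t} such sequences, giving at most 16^{|Z|+2t} outcomes in total. ∎

## 6. A decomposition with a dominant part at each node

Let Ĝ be G together with the line edges, each given weight β/t. Write d(X) for the weight of the edges of Ĝ leaving X, and put α = 2β. If U is a union of parts of a target, then d(U) ≤ α.

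A *decomposition* is a tree D together with a *home* node for each vertex of V. Each edge of D splits V into two *sides*. We require d(Y) ≤ α for every side Y.

The *cells* of a node z are:

* the singletons {v} with home z;
* for each component of D−z, the set of vertices whose home lies in that component.

Let E_z be the set of edges of Ĝ joining different cells of z, and let τ(z) be their weight. Thus τ(z) is half the sum of d over the cells. Let μ_z(v) be the weight of the edges of E_z incident with v. Define

φ(z) = max(0, τ(z) − 3α) and Φ = Σ_z φ(z).

The next lemma adapts the refinement step for lean decompositions [BD, CKL+, GKRT].

**Lemma 9.** Suppose we are given a node z and a set S₀ with d(S₀) ≤ α, μ_z(S₀) ≥ 10α and μ_z(V∖S₀) ≥ 10α. In polynomial time we can find a decomposition with at most 2n nodes whose potential Φ is smaller by at least α.

*Proof.*

**Choosing the cut.** Subdivide every edge of E_z by a midpoint, giving both halves the weight of the original edge. Let d\* be the cut function of the new graph. Let Ω be the set of midpoints of the edges with both ends in S₀. By a minimum cut computation, find S ⊆ V minimizing d\*(S∪Ω). Then

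d(S) ≤ d\*(S∪Ω) ≤ d\*(S₀∪Ω) = d(S₀) ≤ α.

The edges of E_z inside S₀ weigh at least (10α−α)/2 = 4.5α. Each of them that is not inside S contributes at least its weight to d\*(S∪Ω). So the edges of E_z inside S weigh at least 3.5α. By the same argument, the edges of E_z inside V∖S weigh at least 3.5α.

Let Y be any subset of a cell of z. The functions d and d\* agree on subsets of Y. Submodularity and posimodularity of cut functions give

d\*(Y) + d\*(S∪Ω) ≥ d\*(Y∩S) + d\*(S∪Y∪Ω),

d\*(Y) + d\*(S∪Ω) ≥ d\*(Y∖S) + d\*((S∖Y)∪Ω).

By the minimality of S,

d(Y∩S) ≤ d(Y) and d(Y∖S) ≤ d(Y). (4)

**The new decomposition.** Take two copies D′ and D″ of D, and join the copies z′ and z″ of z. Vertices of S keep their homes in D′, and all other vertices keep theirs in D″.

For each edge of D, the side away from z lies in a cell of z. So (4) and the bound d(S) ≤ α show that the result is a decomposition.

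**The potential.** Let x ≠ z. A cell Y of x that is not in the direction of z lies in a cell of z, and becomes Y∩S at x′. The remaining cell has the form V∖Y, where Y lies in a cell of z, and becomes V∖(Y∩S). By (4), τ(x′) ≤ τ(x). Likewise τ(x″) ≤ τ(x).

Now let x be any node, including z. An edge inside S lies in E_{x′} exactly when it lies in E_x, and it never lies in E_{x″}. The symmetric statement holds for V∖S. Hence

τ(x′) + τ(x″) ≤ τ(x) + 2α.

If φ(x′) and φ(x″) are both positive, it follows that φ(x′) + φ(x″) ≤ φ(x) − α. This is the case for x = z, since τ(z′), τ(z″) ≥ 3.5α. If at most one is positive, then x ≠ z, and the bounds τ(x′), τ(x″) ≤ τ(x) give φ(x′) + φ(x″) ≤ φ(x). So Φ drops by at least α.

Finally, among the nodes that are nobody's home, repeatedly delete leaves and suppress nodes of degree two. This creates no new side and does not change E_x at any remaining node. At most 2n nodes remain. ∎

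**Lemma 10.** In time O\*(2^{O(t)}) one can compute a decomposition with at most 2n nodes that has the following property. For every target P and every node z, some part C of P satisfies μ_z(V∖C) ≤ 40α.

*Proof.* Start with a single node. For each node z, apply Lemma 7 to μ_z with every M = 40α·2^q, q ≥ 0, that is at most 2μ_z(V). Pool the resulting lists.

For every pair of disjoint listed sets A, A′ with μ_z(A), μ_z(A′) ≥ 10α, compute a minimum A–A′ cut in Ĝ. If one has weight at most α, apply Lemma 9 and repeat the search on the new decomposition. Initially Φ ≤ (|E|+n)β, so there are at most |E|+n refinements.

On termination the following holds:

> If U and V∖U are both t-sets and d(U) ≤ α, then μ_z(U) < 20α or μ_z(V∖U) < 20α.

Otherwise Lemma 7 would have supplied sets A ⊆ U and A′ ⊆ V∖U that trigger another refinement.

Let P be a target. By F5, order its parts C₁,…,C_j so that every prefix and suffix is connected in H. Let q be the first index with μ_z(C₁∪…∪C_q) ≥ 20α, or let q = j if there is none.

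The parts before C_q have total measure less than 20α. The parts after C_q, if any, also have total measure less than 20α, by the displayed property. Take C = C_q. ∎

## 7. Proof of Proposition 5

Fix the decomposition D from Lemma 10. A side has small boundary weight, but it may have very many light boundary edges. We therefore move the ends of boundary edges to a few *portals*, in the spirit of [Aro]. We double the precision at each level of a balanced recursion, so that the errors form a geometric series.

### 7.1 Clusters and portals

A *cluster* is a connected set K of nodes of D that is left by at most three edges of D. There are O(n³) clusters. Let V_K be the set of vertices with home in K. Its complement is a union of at most three sides, so d(V_K) ≤ 3α.

A node z ∈ K is a *pivot* if every component of K−z is a cluster. The *pieces* of (K,z) are the singletons with home z and the nonempty sets V_{K′}, where K′ ranges over the components of K−z. The pieces partition V_K, and distinct pieces lie in distinct cells of z.

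For a nonempty set W ⊆ V and v ∈ W, let ν_W(v) be the weight of the edges of Ĝ from v to V∖W. For a *level* i ∈ {0,…,2n}, put

δ_i = δ·2^{−i} and t_i = t·2^{−⌊i/2⌋}.

Define the portal set Z(W,i) by scanning W in increasing order. The first vertex is a portal. A later vertex v is a portal if the vertices of W after the previous portal, up to and including v, have total ν_W at least δ_i.

Map each v ∈ W to the last portal that is at most v. The vertices mapped to one portal form its *fiber*.

If v ∈ W, v > 1 and v−1 ∉ W, then ν_W(v) ≥ β/t ≥ δ_i, so v is a portal. This gives two properties.

* **(P1)** Every fiber is an interval of the line, and its non-portal vertices have total ν_W less than δ_i.
* **(P2)** Every portal v > 1 is the right end of an interval I_v ⊆ W with ν_W(I_v) ≥ δ_i. These intervals are pairwise disjoint.

For (P2), take I_v = {v} if v−1 ∉ W. Otherwise take the vertices after the previous portal, up to and including v.

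For a cluster K with W = V_K ≠ ∅, a pivot z and a level i < 2n, we use this notation:

* W₁, W₂, … are the pieces of (K,z).
* Z₀ = Z(W,i), and p: W → Z₀ is its portal map.
* Z_a = Z(W_a,i+1) for a ≥ 1, and Z′ is the union of these sets.
* p′: W → Z′ is the map that agrees with the portal map of each piece.
* Z = Z₀ ∪ Z′.

### 7.2 Targets induce few partitions of the portals

**Lemma 11.** In time O\*((2R)^{O(t)}) one can compute a list Π(K,z,i) of partitions of Z. It contains P[Z] for every target P that has at most t_i breakpoints with both ends in W.

*Proof.* Let C be the part of P given by Lemma 10 at z. Since P is rigid, V∖C is a t-set. By Lemma 6 we can guess, among O\*(2^{O(t)}) options, a set X ⊇ V∖C with d_H(X) ≤ 3t and μ_z(X) ≤ 240α.

We first bound |Z∩X|. For v ∈ W_a we have ν_{W_a}(v) ≤ μ_z(v) + ν_W(v). The sum of these quantities over W∩X is therefore at most 243α.

Apply (P2) to the pieces. At most 243α/δ_{i+1} portals of Z′ have I_v ⊆ X. For any other portal v > 1 in Z′∩X, the interval I_v contains a line edge leaving X, so there are at most 3t of these. Also |Z₀| ≤ 1 + 3α/δ_i. Since α/δ = 2Rt, we obtain

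|Z∩X| = O(2^i R t).

At most 3α/(β/t) = 6t line edges leave W. So W∩X has at most 9t maximal intervals. Sort Z∩X, and split the sorted list between consecutive elements in two cases:

1. They lie in different maximal intervals of W∩X.
2. They lie in the same maximal interval but in different parts of P.

Splits of the first kind are known. Each split of the second kind has its own breakpoint inside W, so there are at most t_i of them, and we guess them. With y = 1/(2^i R) ≤ 1, the number of guesses is at most

Σ_{q≤t_i} binom(|Z∩X|, q) ≤ y^{−t_i}(1+y)^{|Z∩X|} ≤ (2^i R)^{t_i} e^{O(t)} ≤ (2R)^{O(t)}.

The last step uses t_i ≤ t and i·t_i ≤ 2t.

For the correct guess, Z∩X is split into at most 10t groups, each inside one part of P. The set Z∖X lies inside C and forms one more group. Choose a representative of each nonempty group and apply Lemma 8 to the representatives. Extend each listed partition to the groups. One of the results is P[Z]. ∎

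### 7.3 The dynamic program

A *state* (K,i,σ,j) consists of a cluster K with W = V_K ≠ ∅, a level i, a partition σ of Z(W,i), and an integer 1 ≤ j ≤ n. Write σ(u) for the class containing u.

A *labeling* for this state is a function f on W that takes at least j distinct values. Each value is either a class of σ or a *fresh* label. Its *score* is

sc(f) = w({uv ∈ E : u,v ∈ W, f(u) ≠ f(v)}) + Σ_{v∈W} ν_W(v)·[f(v) ≠ σ(p(v))].

For a singleton piece with home z, we use the trivial labeling, with j = 1 and score zero.

**Gluing.** Let π be a partition of Z. For each piece W_a, let f_a be a labeling at level i+1 for the partition π[Z_a] and an integer j_a. Rename fresh labels so that different pieces use different ones.

Replace each class of π[Z_a] by the class of π containing it, and let f be the union of the resulting functions. Identify the classes of π that meet Z₀ with the classes of σ = π[Z₀]. Regard all other values as fresh. Define

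g = |π[Z′]| + Σ_a (j_a − |π[Z_a]|),

c(π) = Σ_{uv∈E joining different pieces} w(uv)·[π(p′(u)) ≠ π(p′(v))] + Σ_{v∈W} ν_W(v)·[π(p′(v)) ≠ π(p(v))].

**Lemma 12.** The function f takes at least g values, and sc(f) ≤ c(π) + Σ_a sc(f_a).

*Proof.* Suppose f_a leaves u_a classes of π[Z_a] unused. Then it uses at least j_a − |π[Z_a]| + u_a fresh labels. At most Σ_a u_a of the classes of π that meet Z′ are unused by f. Adding these counts gives the first claim.

For the second, put Δ(v) = [f(v) ≠ π(p′(v))]. An edge inside a piece costs the same under f as under f_a. For an edge uv joining different pieces,

[f(u) ≠ f(v)] ≤ Δ(u) + [π(p′(u)) ≠ π(p′(v))] + Δ(v).

For a boundary term,

[f(v) ≠ π(p(v))] ≤ Δ(v) + [π(p′(v)) ≠ π(p(v))].

For v ∈ W_a, the total coefficient of Δ(v) is

w(edges of G from v to W∖W_a) + ν_W(v) ≤ ν_{W_a}(v). (5)

The right side is the coefficient of Δ(v) in sc(f_a). ∎

**The algorithm.** Process the levels from 2n−1 down to 0. For each cluster K with V_K ≠ ∅, each pivot z, each π ∈ Π(K,z,i) and each j, do the following.

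1. Among the stored labelings of the pieces for the partitions π[Z_a], choose one per piece so as to minimize Σ_a sc(f_a) subject to g ≥ j. This is a knapsack computation over the integers j_a ≤ n and takes polynomial time.
2. If such a choice exists, glue the labelings. Store the result for the state (K,i,π[Z₀],j), unless a labeling of no larger score is already stored.

Only states reached in this way are stored. By Lemma 11, the total time is O\*((2R)^{O(t)}).

For K = V(D) we have W = V and ν_V = 0, and the only portal is vertex 1. The score of a labeling is then exactly the weight of the partition it defines. Let Q_j be the partition stored for this cluster at level 0 with parameter j, if there is one. It has at least j parts.

### 7.4 The error bound

Fix a target P. Give each node of D a *mass* equal to the number of breakpoints {v,v+1} for which it is the home of v. The total mass is at most t.

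**A recursion for P.** Start with V(D) at level 0. Split each cluster at a node z chosen as follows, and pass the components to the next level.

* At an even level the cluster will have at most two leaving edges. Choose a centroid for the mass. Every component has at most half the mass and at most three leaving edges.
* At an odd level, if there are three leaving edges, choose the median in D of their three ends in the cluster. If there are one or two, choose the end of one of them in the cluster. In either case every component has at most two leaving edges.

Each chosen node is thus a pivot. Every cluster at level i has mass at most t_i, so Lemma 11 applies to it. Each step removes a node, so all clusters occur at levels below 2n. We discard clusters with V_K empty.

**The dynamic program can follow this recursion.** At each step take π = P[Z] and j_a = |P[W_a]|. Every part of P that meets W either meets Z′, or meets some W_a without meeting Z_a. Hence g ≥ |P[W]|.

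By induction and Lemma 12, a labeling is stored for the state (K,i,P[Z₀],|P[W]|). Its score is at most the sum of c(π) over this step and all steps below it. In particular, Q_{|P|} exists, and its weight is at most the sum of c(π) over the whole recursion.

**Summing the costs.** Let err(W,i) be the total ν_W of the vertices of W that P separates from their level-i portals. It is zero for singletons. Apply the triangle inequality as in Lemma 12, now to the parts of P, and use (5). This gives

c(π) ≤ w(edges that cross P and join different pieces) + err(W,i) + Σ_a err(W_a,i+1).

Each edge of G joins different pieces at exactly one step. Each error term appears at most twice. Therefore

w(Q_{|P|}) ≤ w(P) + 2 Σ_{(K,i) in the recursion} err(V_K,i).

At a fixed level i the sets V_K are disjoint, so their fibers are disjoint intervals. By (P1), a fiber contributes to the error only if it contains a breakpoint, and then it contributes less than δ_i. The total error at level i is thus at most δ_i·b(P). Hence

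w(Q_{|P|}) ≤ w(P) + 2b(P) Σ_{i≥0} δ·2^{−i} = w(P) + 4δ·b(P).

Finally, suppose every edge of G has weight at least δ. Then so does every edge of Ĝ, because β/t ≥ δ. By (P1), every non-portal vertex has ν_W = 0, so all error terms vanish.

This proves Proposition 5, and with it Theorems 1–3. ∎
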